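\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{alphacor}[alphatheorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\eps}{\varepsilon}

\title{Fixed point sets of recurrent symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

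\begin{document}

\begin{abstract}
We answer a question of Ginzburg and G\"urel from 2019 for
symplectomorphisms of closed monotone symplectic manifolds: if the
iterates of a non-trivial symplectomorphism accumulate at the identity in
the $C^1$ topology, then its fixed point set has empty interior. This
extends Newman's theorem on periodic transformations to symplectic
approximate identities. In particular, such a map either has finite order
or has a meagre set of periodic points.

Our approach is to place a small Hamiltonian bump in the fixed region and
to apply Floer-theoretic Smith theory to each prime factor of a return
time separately. The primes are then combined by a doubling property of
spectral invariants, which recurrence forces on the iterates of the map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the basic facts about transformation groups is Newman's theorem
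\cite{Ne}: a periodic homeomorphism of a connected manifold which is the
identity on a non-empty open set is the identity. In this paper we ask
whether periodicity can be weakened to recurrence, in the setting of
symplectic dynamics.

A smooth diffeomorphism $\phi$ of a closed manifold is called
\emph{$C^1$-recurrent} if $\phi^{k_i}\to\id$ in the $C^1$ topology for some
sequence $k_i\to\infty$. Such maps are also known as rigid maps or
approximate identities. Elements of compact Lie groups are recurrent. So
are many maps produced by the Anosov--Katok method \cite{AK,LRS}, which can
be ergodic and need not preserve any Riemannian metric. The linearization
argument that proves Newman's theorem for smooth actions is therefore not
available.

Ginzburg and G\"urel asked whether the fixed point set of a non-trivial
approximate identity must have empty interior
\cite[Question 2.3]{GG19}. They described the question as completely open
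in general, even in the $C^1$ topology, and singled out its restriction to
Hamiltonian maps \cite[\S3]{GG19}, working on symplectically aspherical
and monotone manifolds.

Several cases are known. For closed surfaces the answer is positive by
the work of Kolev and P\'erou\`eme \cite{KP}. For maps whose iterates are
equicontinuous it would follow from the Hilbert--Smith conjecture, as noted
in \cite{GG19}; see \cite{Sh24} for a symplectic case of that conjecture
and \cite{OAI} for a recently announced general proof. On symplectically
aspherical manifolds \cite{Po,GG19} and on negatively monotone ones
\cite{Su}, non-trivial $C^1$-recurrent Hamiltonian diffeomorphisms do not
exist at all. Stronger non-recurrence results, for the spectral norm, were
obtained in \cite{CGG24,AS}. None of these results settles the monotone
case in dimension at least four. There, as on $\mathbb{C}P^n$, recurrent
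maps do exist, and an argument has to make use of the open set of fixed
points.

\subsection*{Monotone manifolds}

We call a closed connected symplectic manifold $(M^{2n},\omega)$
\emph{monotone} if $[\omega]=\kappa\,c_1(TM)$ on $\pi_2(M)$ for some
$\kappa>0$, and these classes do not vanish on $\pi_2(M)$. Our main result
answers the question for $C^1$-recurrent symplectomorphisms of all such
manifolds.

\begin{alphatheorem}\label{thm:main}
Let $(M,\omega)$ be a closed monotone symplectic manifold, and let
$\phi\neq\id$ be a symplectomorphism which is the identity on a non-empty
open set. Then there exists $\delta>0$ such that
\[
d_{C^1}(\phi^k,\id)\geq\delta
\]
for all integers $k\geq1$. Equivalently, the fixed point set of a
non-trivial $C^1$-recurrent symplectomorphism of $M$ has empty interior.
\end{alphatheorem}

The proof appears in \S\ref{sec:proof}. Nothing is assumed about the rate
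of recurrence, the arithmetic of the return times, the other periodic
points of $\phi$, or the quantum homology of $M$. We record two
consequences.

\begin{alphacor}\label{cor:baire}
A $C^1$-recurrent symplectomorphism of a closed monotone symplectic
manifold either has finite order or has a meagre set of periodic points.
\end{alphacor}

\begin{alphacor}\label{cor:flow}
Let $H$ be a non-constant smooth function on a closed monotone symplectic
manifold. If its Hamiltonian flow satisfies $\phi_H^{t_i}\to\id$ in the
$C^1$ topology for some $t_i\to\infty$, then the critical set of $H$ has
empty interior.
\end{alphacor}

Both monotonicity and the $C^1$ topology are essential for our argument,
in Lemma \ref{lem:balanced}. We do not know the answer to the following
question, and we do not address the other part of
\cite[Question 2.3]{GG19}, on the differential at isolated fixed points.

\begin{question}
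Does Theorem \ref{thm:main} hold for the $C^0$ distance, or on all closed
symplectic manifolds?
\end{question}

\subsection*{Outline of the proof}

Suppose that $\phi$ is recurrent and is the identity on a ball $B$. We
measure the size of $\phi^j$ by a variant $\nu(j)$ of the spectral norm, in
which the fundamental class may be replaced by any unit of quantum homology
of the same degree. Let $k$ be a time at which $\phi^k$ is $\delta$-close
to the identity.

First, let $q$ be a power of a prime $p$ dividing $k$. We insert a bump of
height $\rho/q$ in $B$. The $q$-th iterate of the modified map is close to
a bump of height $\rho$, so its Floer barcode has no long finite bars. By
Smith theory the maximum of the small bump then carries a homology class.
We show that this class is a unit, which gives $\nu(k/q)\leq\delta/q$ over
$\F_p$ (Proposition \ref{prop:root}). We then transfer the estimate to
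$\Q$ (Proposition \ref{prop:rational}).

The main difficulty is that $k$ may have many prime factors. One cannot
iterate Smith theory across different primes, as the examples of Conner and
Floyd \cite{CF} show for ordinary group actions. Instead we use that the
numbers $k/q$ generate $\Z/k\Z$. The triangle inequality alone would lose a
factor proportional to the number of primes dividing $k$. To avoid this
loss we show that $\nu(2j)=2\nu(j)$ whenever $\nu(j)$ is small
(Proposition \ref{prop:double}). This resets the error each time a prime is
added, and gives $\nu(E)=O(\delta)$ for a fixed integer $E$. Hence
$\phi^E=\id$.

Several ingredients have earlier sources. Modifying a Hamiltonian where it
is constant, in order to obstruct recurrence, is a technique used by
Alizadeh and Shelukhin \cite[\S7]{AS} on aspherical manifolds. Floer-theoretic
Smith theory is due to Seidel \cite{Se15}, Shelukhin--Zhao \cite{ShZ} and
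Shelukhin \cite{Sh22}, and was applied to torsion and to $p$-adic actions
in \cite{AtS,Sh24}. Lemma \ref{lem:balanced} is an argument of the kind
used in \cite{Po,Su}, applied to the augmented action of \cite{GG09}.
Doubling as a means of excluding small subgroups is familiar from the
solution of Hilbert's fifth problem \cite{Tao}.

\subsection*{Organization of the paper}

Section \ref{sec:floer} collects the Floer theory that we need and derives
a Smith inequality for long bars in the presence of a spectral gap. Section
\ref{sec:recurrent} studies actions and indices of a recurrent map and
proves the doubling property. Section \ref{sec:roots} treats the roots of
prime power order of a return. The proofs of Theorem \ref{thm:main} and its
corollaries are in Section \ref{sec:proof}.

\section{Hamiltonian Floer theory}\label{sec:floer}

Throughout, $M$ is monotone, $N\geq1$ is its minimal Chern number, and
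$\lambda=\kappa N$ is the positive generator of $\omega(\pi_2(M))$. We refer
to \cite{MS12,Sh22} for the standard constructions. They are defined over
$\Z$ and over any field $\K$, compatibly with change of coefficients.

\subsection{Filtered Floer homology}

Hamiltonians are smooth functions on $\R/\Z\times M$. They are not assumed
to have zero mean. We put
\[
\|F\|=\int_0^1\max_M|F_s|\,ds,\qquad F^{(j)}(s,x)=jF(js,x)\quad(j\in\Z),
\]
so that $F^{(j)}$ generates the $j$-th iterate of the time-one map of $F$.

By an orbit we mean a contractible one-periodic orbit. A capped orbit
$\bar x$ has an action
$\A(\bar x)=\int_0^1F(s,x(s))\,ds-\int_{\bar x}\omega$ and a mean index
$\Delta(\bar x)$. Both are homogeneous under iteration. The set of actions
is denoted by $\Spec(F)$. Recapping changes $(\A,\Delta)$ by an integer
multiple of $(\lambda,2N)$, so the \emph{augmented action}
$\A-\kappa\Delta/2$ does not depend on the capping.

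The Conley--Zehnder index $\mu$ is normalized to equal $n$ at a
non-degenerate maximum with small Hessian. When the orbits involved are
non-degenerate, one has (see \cite{SZ,Se15})
\begin{equation}\label{eq:index}
|\mu(\bar x)-\Delta(\bar x)|\leq n,\qquad |\mu(\bar x^2)-2\mu(\bar x)|\leq n .
\end{equation}

For non-degenerate $F$ the Floer complex $\CF_*(F)$ is generated by capped
orbits and has finite rank in each degree. The orbits of action less than
$a$ span a subcomplex, with homology $\HF_*^{<a}(F)$. For degenerate $F$
this group is defined by a small perturbation when $a\notin\Spec(F)$, and
as a direct limit from the left otherwise. It depends only on the homotopy
class of the isotopy and on the mean value of $F$. We use the PSS
isomorphism to identify $\HF_*(F)$ with $\QH_{*+n}$, where
\[
\QH_*=H_*(M)\otimes\Z[t,t^{-1}],\qquad \deg t=2N .
\]
The group $\HF^{<a}(0)$ is the subgroup of $\QH$ spanned by the classes
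$\alpha t^j$ with $j\lambda<a$. In particular, for $0<a<\lambda$,
\begin{equation}\label{eq:low}
\HF^{<a}_n(0)=H_{2n}(M),\qquad \HF^{<a}_{n-1}(0)=H_{2n-1}(M).
\end{equation}

\subsection{Products and spectral invariants}

The pair-of-pants product
\[
\HF^{<a}(F)\otimes\HF^{<a'}(F')\to\HF^{<a+a'}(F\natural F'),
\]
where $F\natural F'$ generates the composition, is associative and unital,
and induces the quantum product. The degree $2n$ part $\QH_{2n}(\K)$ is a
finite-dimensional commutative algebra with identity element $[M]$. By a
\emph{unit} we mean an invertible element of this algebra.

For $0\neq u\in\QH_{2n}(\K)$, let $c(u,F)$ be the infimum of those $a$ for
which $u$ lies in the image of $\HF^{<a}(F)$. This number belongs to
$\Spec(F)$. It is monotone and $1$-Lipschitz in $F$, and it satisfies the
triangle inequality $c(uv,F\natural F')\leq c(u,F)+c(v,F')$. If
$c([M],F)+c([M],F^{(-1)})\leq0$, then the time-one map of $F$ is the
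identity \cite{Oh}.

The triangle inequality and \eqref{eq:low} give a uniqueness statement. If
$u$ is a unit and $w\neq0$, then
\begin{equation}\label{eq:unique}
c(w,F)+c(u^{-1},F^{(-1)})<\lambda\quad\Longrightarrow\quad w\in\K\cdot u .
\end{equation}
The next lemma is the interleaving argument of Kislev and Shelukhin
\cite{KS}, with $[M]$ replaced by a unit.

\begin{lemma}\label{lem:interleave}
Let $u$ be a unit with $c(u,F)<\eps$ and $c(u^{-1},F^{(-1)})<\eps$.
\begin{enumerate}
\item A class in $\HF^{<a}(F)$ which vanishes in $\HF(F)$ already vanishes
in $\HF^{<a+2\eps}(F)$.
\item If $\eps<a<\lambda-\eps$ and $[a,a+2\eps]\cap\Spec(F)=\emptyset$,
then the map $\HF^{<a}(F)\to\QH$ is injective, with image
$u\cdot\HF^{<a}(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $u$ and $u^{-1}$ to $\HF^{<\eps}(F)$ and $\HF^{<\eps}(F^{(-1)})$. The
product of the lifts is $[M]\in\HF^{<2\eps}(0)$, because this group injects
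into $\QH$. Multiplication by the lifts therefore factors the natural map
as
\[
\HF^{<a}(F)\to\HF^{<a+\eps}(0)\to\HF^{<a+2\eps}(F).
\]
The middle group injects into $\QH$, which proves (1). In case (2) the
composition is an isomorphism. Hence $\HF^{<a}(F)$ injects into $\QH$, with
image contained in $u\cdot\HF^{<a+\eps}(0)$. Multiplication by the lift of
$u$ shows that the image contains $u\cdot\HF^{<a-\eps}(0)$. Both groups
equal $u\cdot\HF^{<a}(0)$.
\end{proof}

We also use the regularity of zero energy pairs of pants, proved by Seidel
\cite{Se15} for two factors and by \c{C}ineli, Ginzburg and G\"urel
\cite[\S3]{CGG20} in general.

\begin{prop}\label{prop:pants}
Let $F^{(r)}$ be non-degenerate, and let $\bar x$ be a capped orbit of $F$,
all of whose iterates are non-degenerate, with
$\mu(\bar x)=\mu(\bar x^r)=n$. Then the $r$-fold product
$\bar x*\cdots*\bar x\in\CF_n(F^{(r)})$ equals $\pm\bar x^r$ plus terms of
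strictly smaller action.
\end{prop}

We say that a chain has \emph{leading term} $\bar x$ if it is a non-zero
multiple of $\bar x$ plus terms of strictly smaller action. The product
does not increase total action. So in the setting of Proposition
\ref{prop:pants}, the $r$-th power of a chain with leading term $\bar x$
has leading term $\bar x^r$.

\subsection{Loops which fix a ball}

\begin{lemma}\label{lem:loops}
Let $F$ and $G$ vanish on an open ball $B$ and have the same time-one map.
Let $f$ be a function supported in $B$, possibly zero. Then there is a
bijection between the capped orbits of $F+f$ and $G+f$ which preserves base
points, actions and mean indices. The filtered Floer homologies of $F+f$
and $G+f$ are isomorphic. Moreover, there is a unit $S$ with
\[
c(S,F)=c([M],G),\qquad c(S^{-1},F^{(-1)})=c([M],G^{(-1)}).
\]
\end{lemma}

\begin{proof}
The two isotopies differ by a Hamiltonian loop whose Hamiltonian vanishes
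on $B$. Lift its action on contractible loops to capped loops, so that a
constant loop in $B$ with its constant capping is fixed. By \cite{Se97},
see also \cite[\S12.5]{MS12}, the lift identifies the Floer complexes up to
constant shifts of action and index. On $\QH$ it induces multiplication by
an invertible element $S$, and the inverse loop induces multiplication by
$S^{-1}$. Evaluating at the constant loop in $B$ shows that both shifts are
zero.
\end{proof}

\subsection{Barcodes and a Smith inequality}\label{sec:smith}

Let $F$ be non-degenerate. Over a field $\K$ the groups $\HF^{<a}(F)$ are
described by a barcode, in which every capped orbit accounts for exactly
one endpoint of a bar. Let $\beta_1,\beta_2,\dots$ be the lengths of the
finite bars, where bars related by recapping are counted once. We write
$L_\tau(F)$ for the number of indices $j$ with $\beta_j\geq\tau$.

There is an equivalent description \cite{UZ,Sh22}. Let $\Lambda^0_\K$ be the
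ring of series $\sum a_iT^{e_i}$ with $a_i\in\K$ and $0\leq e_i\to\infty$.
Let $\CF(F;\Lambda^0_\K)$ be the free module on the orbits of $F$. Its
differential $\partial$ weights each Floer trajectory by $T^e$, where $e$
is the drop in action along it. The homology is the direct sum of a free
module of rank $\dim H_*(M;\K)$ and the modules
$\Lambda^0_\K/T^{\beta_j}\Lambda^0_\K$.

In the rest of this subsection barcodes are taken over $\F_p$. The
following statement summarizes the properties of the $\Z/p$-equivariant
Tate complex and of the equivariant product isomorphism. For monotone
manifolds they are established by Shelukhin in the proof of
\cite[Theorem D]{Sh22}, building on \cite{Se15,ShZ}; see also \cite{BSWX}.

\begin{theorem}\label{thm:tate}
Let $p$ be a prime and suppose that $F^{(p)}$ is non-degenerate. Put
$\mathcal K=\F_p((\xi))$ and $C=\CF(F^{(p)};\Lambda^0_{\mathcal K})$. There
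is a differential $\hat\partial$ on $C\oplus C$ with the following
properties.
\begin{enumerate}
\item Each matrix entry from a copy of an orbit $x$ to a copy of an orbit
$x'$ is a sum of terms $g_e(\xi)T^e$. Here $g_e\in\F_p[[\xi]]$, and
$e\geq0$ equals $\A(\bar x)-\A(\bar x')$ for some cappings.
\item At $\xi=0$ the matrix of $\hat\partial$ is block triangular, with
diagonal blocks $\pm\partial$.
\item The homology of $\hat\partial$ is the direct sum of a free module of
rank $2\dim H_*(M;\F_p)$ and two copies of
$\Lambda^0_{\mathcal K}/T^{p\beta_j}\Lambda^0_{\mathcal K}$ for each finite
bar length $\beta_j$ of $F$.
\end{enumerate}
\end{theorem}

Shelukhin deduces an inequality for the total length of the bars. We have
no control over the number of short bars, so we need a version that ignores
them. It is close to the inequalities for action windows in
\cite{ShZ,Al}.

\begin{prop}\label{prop:smith}
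Suppose that $F^{(p)}$ is non-degenerate, that $0<2\sigma<\tau\leq\lambda$,
and that no difference of two elements of $\Spec(F^{(p)})$ lies in
$(\sigma,\tau)$. Then
\[
L_{\tau/p}(F)\leq L_\tau(F^{(p)}).
\]
\end{prop}

\begin{proof}
Call two capped orbits of $F^{(p)}$ close if their actions differ by at
most $\sigma$. Since $2\sigma<\tau$, this is an equivalence relation. Since
$\sigma<\lambda$, recapping permutes the classes freely. Choose one class
from each orbit of this permutation action. This selects a capping for each
orbit $x$, and we denote its action by $a(x)$.

Let $D$ be the matrix of $\partial$ or of $\hat\partial$. Modulo $T^\tau$
it is block diagonal with respect to the chosen classes, with entries
$d_{xx'}T^{a(x)-a(x')}$, where $d_{xx'}\in\F_p[[\xi]]$. Apply Gaussian
elimination to the matrix with these entries, always pivoting at an entry
of least valuation in $T$. Each step preserves the form of the entries,
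with $d_{xx'}\in\mathcal K$. We reach a diagonal matrix with exactly
$\operatorname{rank}_{\mathcal K}(d_{xx'})$ non-zero entries, all of
valuation at most $\sigma$. The elementary divisors of $D$ of valuation
less than $\tau$ depend only on $D$ modulo $T^\tau$. Hence their number is
$\operatorname{rank}_{\mathcal K}(d_{xx'})$.

Denote this number by $s$ for $\partial$ and by $\hat s$ for
$\hat\partial$. Setting $\xi=0$ cannot increase the rank, so
$\hat s\geq2s$ by property (2). Let $m$ be the number of orbits of
$F^{(p)}$ and let $b=\dim H_*(M;\F_p)$. Counting ranks in the two
complexes, and using property (3), we get
\[
m=b+2L_\tau(F^{(p)})+2s,\qquad 2m=2b+4L_{\tau/p}(F)+2\hat s .
\]
The inequality follows.
\end{proof}

\section{Actions and indices of a recurrent map}\label{sec:recurrent}

In this section and the next, $\phi$ is a $C^1$-recurrent symplectomorphism
which is the identity on an open Darboux ball $B$. Every iterate of $\phi$
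has the same properties. We assume in addition that $\phi$ is so close to
the identity that the following construction applies to it.

\subsection{Short Hamiltonians}\label{sec:short}

Let $\psi$ be a symplectomorphism $C^1$-close to the identity. In a
Weinstein neighborhood of the diagonal, its graph is the graph of a closed
one-form $\alpha_\psi$ whose zeros are the fixed points of $\psi$. The
forms $s\alpha_\psi$, $0\leq s\leq1$, define the \emph{short isotopy} from
$\id$ to $\psi$; see \cite[Chapters 9 and 10]{MS17}. This isotopy fixes
$\Fix(\psi)$ pointwise and has flux $\pm[\alpha_\psi]$. It converges in
$C^1$ to the constant isotopy as $\psi\to\id$.

Suppose that $\alpha_\psi=dW$ and $B\subset\Fix(\psi)$, and normalize $W$
to vanish on $B$. By the Hamilton--Jacobi equation, the short isotopy is
generated at time $s$ by $\pm W$ composed with a diffeomorphism that fixes
$\Fix(\psi)$ pointwise. After reparametrizing time we obtain a periodic
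Hamiltonian $G$, the \emph{short Hamiltonian} of $\psi$. It vanishes on $B$
and all its orbits are constant, so
\[
\Spec(G)\subset[-\|G\|,\|G\|]+\lambda\Z .
\]
As $\psi\to\id$, the norm $\|G\|$ tends to zero, and so do the mean indices
of the orbits with their constant cappings.

\begin{lemma}\label{lem:exact}
The form $\alpha_{\phi^m}$ is exact whenever it is defined.
\end{lemma}

\begin{proof}
The $m$-th power of the short isotopy of $\phi$ and the short isotopy of
$\phi^m$ differ by a loop $\{\ell_s\}$ of symplectomorphisms fixing $B$
pointwise. Let $\gamma$ be a closed curve based in $B$, and consider the
torus $(s,s')\mapsto\ell_s(\gamma(s'))$. It collapses the circle $s'=0$ to
a point, so its homology class is spherical. The differentials $D\ell_s$
identify the pullback of $TM$ to the torus with a bundle pulled back from
$\gamma$, so $c_1$ vanishes on the torus. By monotonicity so does $\omega$.
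Thus the loop has zero flux, that is, $[\alpha_{\phi^m}]=m[\alpha_\phi]$.
Letting $m$ run through return times gives $[\alpha_\phi]=0$, and the lemma
follows.
\end{proof}

From now on $H$ denotes the short Hamiltonian of $\phi$. All the
Hamiltonians $H^{(j)}$ vanish on $B$.

\subsection{Action equals mean index}

\begin{lemma}\label{lem:balanced}
For every $j\in\Z$, every capped orbit of $H^{(j)}$ satisfies
$\A=\kappa\Delta/2$.
\end{lemma}

\begin{proof}
Let $x$ be an orbit of $H^{(j)}$ with augmented action $a$, and let
$\phi^{k_i}\to\id$. As an orbit of $H^{(jk_i)}$, the iterate of $x$ has
augmented action $k_ia$. For large $i$ the map $\phi^{jk_i}$ has a short
Hamiltonian. By Lemma \ref{lem:loops}, $k_ia$ is also the augmented action
of the constant orbit $x(0)$ of this Hamiltonian, and so it tends to zero.
Hence $a=0$.
\end{proof}

Put $\eps_0=\kappa/100$, and note that $\eps_0\leq\lambda/100$. The orbits
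of a small perturbation of $H^{(j)}$ are close to orbits of $H^{(j)}$, and
the action and the mean index are continuous. Therefore every capped orbit
of a sufficiently $C^\infty$-small perturbation of $H^{(j)}$ satisfies
\begin{equation}\label{eq:balanced}
|\A-\kappa\Delta/2|<\eps_0 .
\end{equation}

\subsection{The doubling property}

For a field $\K$ and $j\in\Z$ define
\[
\nu_\K(j)=\inf_u\ \max\bigl\{c(u,H^{(j)}),\ c(u^{-1},H^{(-j)})\bigr\},
\]
where the infimum is over all units $u\in\QH_{2n}(\K)$. By the triangle
inequality, $\nu_\K$ is non-negative, even and subadditive, and
$\nu_\K(0)=0$.

\begin{prop}\label{prop:double}
If $\nu_\K(j)<\eps_0$, then $\nu_\K(2j)=2\nu_\K(j)$.
\end{prop}

\begin{proof}
Choose a unit $u$ for which both spectral invariants in the definition of
$\nu_\K(j)$ are less than $\eps_0$. By \eqref{eq:unique}, any other such
unit is a scalar multiple of $u$. In the same way, any unit for which both
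spectral invariants in the definition of $\nu_\K(2j)$ are less than
$2\eps_0$ is a scalar multiple of $u^2$. So the two infima are attained at
$u$ and $u^2$. By symmetry it suffices to prove that
$c(u^2,H^{(2j)})=2c(u,H^{(j)})$.

Let $F$ be a perturbation of $H^{(j)}$ all of whose iterates are
non-degenerate, and whose capped orbits have pairwise distinct actions. We
take it so small that \eqref{eq:balanced} holds for $F$ and $F^{(2)}$, and
that $c(u,F)$ and $c(u^{-1},F^{(-1)})$ are less than $\eps_0$. By
continuity it is enough to show that $c(u^2,F^{(2)})=2c(u,F)$.

Represent $u$ by a cycle $Z\in\CF_n(F)$ whose leading term $\bar x$ has
action $c(u,F)$. By \eqref{eq:balanced} we have
$\Delta(\bar x)<4\eps_0/\kappa=1/25$. The first inequality in
\eqref{eq:index} gives $\mu(\bar x^2)\leq n+2/25$, and the second gives
$\mu(\bar x^2)\geq n$. So $\mu(\bar x^2)=n$. By Proposition
\ref{prop:pants}, the cycle $Z*Z$, which represents $u^2$, has leading term
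$\bar x^2$.

Suppose that $u^2$ has a representative $Z'$ of action less than
$2c(u,F)$. Then $Z*Z-Z'$ is a non-zero boundary of action less than
$2\eps_0$. By Lemma \ref{lem:interleave}(1) it is the boundary of a chain
of degree $n+1$ and action less than $6\eps_0$. However, a capped orbit of
index $n+1$ has $\Delta\geq1$ by \eqref{eq:index}. By \eqref{eq:balanced}
its action exceeds $\kappa/2-\eps_0=49\eps_0$. This is a contradiction.
\end{proof}

\section{Roots of prime power order}\label{sec:roots}

This section is where the ball of fixed points is used to bound spectral
invariants. We first fix some data.

The group $H_*(M;\Z)$ has $p$-torsion for only finitely many primes $p$,
and each algebra $\QH_{2n}(\F_p)$ is finite. So there is an integer
$E\geq1$, depending only on $M$, such that
\begin{equation}\label{eq:E}
u^E=[M]\quad\text{for all units }u\in\QH_{2n}(\F_p),
\text{ whenever $H_*(M;\Z)$ has $p$-torsion.}
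\end{equation}

Let $f\geq0$ be a radial function supported in $B$ whose only critical
values are $0$ and its maximum $\rho$, where $0<\rho\leq\lambda/4$. We
require that the maximum be attained only at the center $y$ of $B$, and
that the flow of $f$ near $y$ be a linear rotation with irrational rotation
number. We take $f$ so $C^2$-small that, for $0<s\leq1$, all orbits of $sf$
are constant and its filtered Floer homology is computed by Morse theory.
For $0<a<\rho$ the set $\{f<a\}$ is the complement of a ball, and its
homology injects into $H_*(M)$. Hence $\HF^{<a}(f)\to\QH$ is injective for
every $a$.

Fix $\delta$ with
\begin{equation}\label{eq:delta}
0<\delta\leq\min\{\rho/20,\ \kappa/(1000E)\}.
\end{equation}
By recurrence there is $k\geq2$ such that both $\phi^k$ and $\phi^{Ek}$
have short Hamiltonians of norm at most $\delta$. Let $G$ be that of
$\phi^k$. By Lemma \ref{lem:loops},
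\begin{equation}\label{eq:spec}
\Spec(H^{(\pm k)})\cup\Spec(H^{(\pm Ek)})\subset[-\delta,\delta]+\lambda\Z,
\end{equation}
and over every field there is a unit $S$ with
\begin{equation}\label{eq:S}
c(S,H^{(k)})\leq\delta,\qquad c(S^{-1},H^{(-k)})\leq\delta .
\end{equation}

\subsection{Coefficients in \texorpdfstring{$\F_p$}{Fp}}

\begin{prop}\label{prop:root}
Let $q>1$ be a power of a prime $p$, and suppose that $q$ divides $k$. Then
there is a unit $u\in\QH_{2n}(\F_p)$ with
\[
c(u,H^{(k/q)})\leq\delta/q,\qquad c(u^{-1},H^{(-k/q)})\leq\delta/q .
\]
\end{prop}

\begin{proof}
We work over $\F_p$, and put $\sigma=3\delta$ and $\tau=\rho/2$.

\emph{Step 1. The modified map.} The $q$-th iterate of $H^{(k/q)}+f/q$ is
$H^{(k)}+f$. Since $H$ vanishes on $B$, the orbits of $H^{(k)}+f$ are the
non-degenerate constant orbit $y$, of action $\rho$ modulo $\lambda$, and
orbits with action in $[-\delta,\delta]+\lambda\Z$. Let $F$ be a small
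perturbation of $H^{(k/q)}+f/q$, unchanged near $y$, such that $F^{(q)}$ is
non-degenerate. We may assume that all orbits of $F^{(q)}$ other than $y$
have action in $[-3\delta/2,3\delta/2]+\lambda\Z$. Let $\bar y$ denote the
orbit $y$ of $F$ with its constant capping. Then
$\mu(\bar y)=\mu(\bar y^q)=n$.

By \eqref{eq:delta}, no difference of two actions of $F^{(q)}$ lies in
$(\sigma,\tau)$. The action of $\bar y^q$ is at distance at least $\tau$
from that of every other capped orbit of $F^{(q)}$. Actions are homogeneous,
so the same two statements hold for $F^{(q/p^i)}$ and its orbit
$\bar y^{q/p^i}$, with $\sigma/p^i$ and $\tau/p^i$ in place of $\sigma$ and
$\tau$.

\emph{Step 2. There are no long finite bars.} By Lemma \ref{lem:loops},
$H^{(k)}+f$ and $G+f$ have the same filtered Floer homology. Since
$\|G\|\leq\delta$, continuation maps interleave the latter with that of $f$
up to a shift by $\delta$. The barcode of $f$ has no finite bars. So, if
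the perturbation is small enough, all finite bars of $F^{(q)}$ have length
at most $3\delta<\tau$. Applying Proposition \ref{prop:smith} repeatedly,
we obtain
\[
L_{\tau/q}(F)\leq\dots\leq L_{\tau/p}(F^{(q/p)})\leq L_\tau(F^{(q)})=0 .
\]

\emph{Step 3. The class carried by the bump.} By Step 1, the bar with
endpoint $\bar y$ has length at least $\tau/q$. By Step 2 it is infinite.
Hence there is a cycle $Z\in\CF_n(F)$ with leading term $\bar y$, whose
class $u\in\QH_{2n}(\F_p)$ is non-zero and satisfies $c(u,F)=\rho/q$.

Since $f\geq0$ and the perturbation is small, monotonicity and continuity
give $c(u,H^{(k/q)})<2\rho/q$. This spectral invariant belongs to
$\Spec(H^{(k/q)})$. So its product with $q$ lies in
$[-\delta,\delta]+\lambda\Z$ by \eqref{eq:spec}. As $2\rho<\lambda-\delta$,
we conclude that
\begin{equation}\label{eq:u}
c(u,H^{(k/q)})\leq\delta/q .
\end{equation}

\emph{Step 4. The class is a unit.} By Proposition \ref{prop:pants}, the
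$q$-th power of $Z$ is a cycle in $\CF_n(F^{(q)})$ with leading term
$\bar y^q$. As in Step 3, $\bar y^q$ is the starting point of an infinite
bar, and it is the only generator of its action. A cycle with this leading
term is therefore not a boundary, so $u^q\neq0$. By \eqref{eq:u} we have
$c(u^q,H^{(k)})\leq\delta$. Now \eqref{eq:S} and \eqref{eq:unique} show
that $u^q$ is a non-zero scalar multiple of $S$. Hence $u$ is a unit.

The same argument with $-k$ in place of $k$ gives a unit $v$ with
$c(v,H^{(-k/q)})\leq\delta/q$. By \eqref{eq:u} and \eqref{eq:unique}, $u$
is a scalar multiple of $v^{-1}$. This proves the second inequality.
\end{proof}

\subsection{Rational coefficients}

To combine different primes we need estimates over a single field. The
exponent $E$ is there to deal with torsion in the homology of $M$.

\begin{prop}\label{prop:rational}
Let $q>1$ be a prime power dividing $k$. Then
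$\nu_\Q(Ek/q)\leq3E\delta/q$.
\end{prop}

\begin{proof}
Let $u$ be the unit of Proposition \ref{prop:root}, and put
\[
w=u^E,\qquad F=H^{(Ek/q)},\qquad \eps=2E\delta/q,\qquad a=3E\delta/q .
\]
Then $c(w,F)<\eps$ and $c(w^{-1},F^{(-1)})<\eps$. By \eqref{eq:spec},
$\Spec(F)$ is disjoint from $(\delta/q,(\lambda-\delta)/q)$, and by
\eqref{eq:delta} this interval contains $[a,a+2\eps]$. So Lemma
\ref{lem:interleave}(2) applies. Together with \eqref{eq:low}, it shows
that $\HF^{<a}_{n-1}(F;\F_p)$ injects into $\QH_{2n-1}(\F_p)$ with image
$w\cdot H_{2n-1}(M;\F_p)$.

We claim that the finitely generated group $\HF^{<a}_{n-1}(F;\Z)$ has no
$p$-torsion. Otherwise it has a cyclic direct summand whose order is a
power of $p$. A generator of this summand has non-zero reduction modulo
$p$. Its image $z\in\QH_{2n-1}(\Z)$ is thus a torsion class whose reduction
$\bar z$ is a non-zero element of $w\cdot H_{2n-1}(M;\F_p)$.

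If $H_*(M;\Z)$ has no $p$-torsion, every torsion class reduces to zero,
which is a contradiction. If it has $p$-torsion, then $w=[M]$ by
\eqref{eq:E}, so $\bar z$ lies in the summand $H_{2n-1}(M;\F_p)\,t^0$. But
$H_{2n-1}(M;\Z)$ is torsion-free, because $M$ is closed and oriented. So
the $t^0$ component of $z$ vanishes and $\bar z=0$. This proves the claim.

By the universal coefficient theorem, every class in $\HF^{<a}_n(F;\F_p)$
now lifts to an integral class. So there is a class in $\HF_n^{<a}(F;\Z)$
whose image $w_+\in\QH_{2n}(\Z)$ reduces to $w$. In the same way there is a
class in $\HF_n^{<a}(F^{(-1)};\Z)$ whose image $w_-$ reduces to $w^{-1}$.
Their product lies in $\HF^{<2a}_n(0;\Z)=\Z\cdot[M]$. Thus $w_+w_-=m[M]$
with $m\equiv1\pmod p$, and in particular $m\neq0$. Over $\Q$ the class
$w_+$ is a unit with inverse $w_-/m$, and both have spectral invariant at
most $a$.
\end{proof}

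\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

A diffeomorphism of finite order is an isometry of some Riemannian metric.
If it is the identity on an open subset of a connected manifold, it is
therefore the identity. So it suffices to show that a $C^1$-recurrent
symplectomorphism $\phi$ which is the identity on a ball $B$ has finite
order.

\emph{Step 1. Reduction.} Let $E$ be as in \eqref{eq:E}. Replacing $\phi$
by an iterate, we may assume that the results of \S\ref{sec:recurrent} and
\S\ref{sec:roots} apply, and that the short Hamiltonian $H$ satisfies
$E\|H\|<\eps_0$. Put $\nu(j)=\nu_\Q(Ej)$.

Take any $\delta$ satisfying \eqref{eq:delta}, choose $k$ as in
\S\ref{sec:roots}, and put $\eta=3E\delta$. Then $3\eta<\eps_0$. By
\eqref{eq:S} and Proposition \ref{prop:rational},
\begin{equation}\label{eq:inputs}
\nu(k)\leq\eta,\qquad \nu(k/q)\leq\eta/q
\quad\text{for every prime power $q>1$ dividing $k$.}
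\end{equation}

\emph{Step 2. Combining the primes.} For a positive divisor $d$ of $k$ set
\[
m(d)=\max_{0\leq i<d}\nu(ik/d).
\]
We have $m(1)=0$. By \eqref{eq:inputs} and subadditivity, $m(q)\leq\eta$
for every prime power $q$ dividing $k$.

We claim that if $d$ and $d'$ are coprime divisors of $k$ with
$m(d)\leq\eta$ and $m(d')\leq\eta$, then $m(dd')\leq\eta$. Let
$0\leq i<dd'$. By the Chinese remainder theorem,
\[
\frac{i}{dd'}=\frac{a}{d}+\frac{a'}{d'}-e
\]
with $0\leq a<d$, $0\leq a'<d'$ and $e\in\{0,1\}$. Hence
\[
m(dd')\leq m(d)+m(d')+\nu(k)\leq3\eta<\eps_0 .
\]
Now choose $i$ at which the maximum $m(dd')$ is attained, and write
$2i=i'+e'dd'$ with $0\leq i'<dd'$ and $e'\in\{0,1\}$. The preceding bound
allows us to apply Proposition \ref{prop:double}, which gives
\[
2m(dd')=\nu\Bigl(\frac{2ik}{dd'}\Bigr)
\leq\nu\Bigl(\frac{i'k}{dd'}\Bigr)+\nu(k)\leq m(dd')+\eta .
\]
This proves the claim. By induction on the number of prime factors of $k$
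we get $m(k)\leq\eta$. In particular $\nu(1)\leq\eta=3E\delta$.

\emph{Step 3. Conclusion.} Since $\delta$ was arbitrary, $\nu_\Q(E)=0$. We
also have $c([M],H^{(\pm E)})\leq E\|H\|<\eps_0$. By \eqref{eq:unique},
every unit for which both spectral invariants in the definition of
$\nu_\Q(E)$ are less than $\eps_0$ is a scalar multiple of $[M]$. Therefore
$c([M],H^{(E)})\leq0$ and $c([M],H^{(-E)})\leq0$. By the non-degeneracy of
the spectral norm, $\phi^E=\id$. \qed

\begin{proof}[Proof of Corollary \ref{cor:baire}]
Every iterate $\phi^j$ is $C^1$-recurrent. If $\phi$ has infinite order,
Theorem \ref{thm:main} shows that each closed set $\Fix(\phi^j)$, $j\geq1$,
is nowhere dense. The set of periodic points is their union.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Fix $s>0$. After passing to a subsequence we may assume that $t_i$
converges in $\R/s\Z$ and that $t_{i+1}-t_i\to\infty$. Then
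$t_{i+1}-t_i=k_is+o(1)$ for some integers $k_i\to\infty$. Since
$\phi_H^{t_{i+1}-t_i}\to\id$, the map $\phi_H^s$ is $C^1$-recurrent. If the
critical set of $H$ has non-empty interior, Theorem \ref{thm:main} gives
$\phi_H^s=\id$. As $s$ is arbitrary, $H$ is constant.
\end{proof}

\end{document}
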